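\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bk}{\overline{k}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\CW}{\mathrm{CW}}
\newcommand{\Ind}{\mathrm{Ind}}
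\newcommand{\Spec}{\mathrm{Spec}}

\title{Canonical local $\varepsilon$-factors in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be an $\ell$-adic sheaf on a smooth projective variety over a perfect field of odd characteristic. Let $\omega$ be a meromorphic $1$-form all of whose iterates under the Cartier operator are closed. We attach a canonical local $\varepsilon$-factor to each connected component of the locus where $\omega$ has a pole or meets the singular support of $\F$, and we prove that the product of these factors is the global $\varepsilon$-factor. The formula is exact and holds for arbitrary ramification. In dimension one it is the product formula of Deligne and Laumon. We also show that the local factors cannot be extended to all $1$-forms while keeping Deligne's rule for a change of form.
\end{abstract}

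\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $k$ be a perfect field of odd characteristic $p$, with Galois group $G_k=\mathrm{Gal}(\bk/k)$. Let $\Lambda$ be $\overline{\mathbb{F}}_\ell$ or $\overline{\Z}_\ell$, with $\ell\neq p$. A constructible complex $\F$ on a proper $k$-scheme $X$ has a global $\varepsilon$-factor
$$
\varepsilon(X,\F)=\det(R\Gamma(X_{\bk},\F))^{-1}:G_k\to\Lambda^\times .
$$
When $X$ is a smooth curve, any nonzero meromorphic $1$-form $\omega$ splits this character into local factors $\varepsilon(X_{(x)},\F,\omega)$. This is the product formula stated by Deligne \cite{De73} and proved by Laumon \cite{La87} over finite fields; see \cite{Ya} and \cite{G1} for torsion coefficients and perfect fields. Its strength is that each local factor depends only on the germ of $(X,\F,\omega)$.

In higher dimension, Guignard \cite{G2} split $\varepsilon(X,\F)$ into contributions of closed points. These depend on a modification of $X$, a projective embedding and a sequence of pencils. The shape that a canonical theory should have was described by Beilinson \cite{Be07}. On a compact real analytic manifold, he showed that a $1$-form which avoids the singular support $SS(\F)$ outside a closed set $Z$ localizes $\det R\Gamma(X,\F)$ on $Z$. He asked in (\cite{Be07}, 0.2) for an $\ell$-adic counterpart.

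A de Rham counterpart was found by Patel \cite{Pa}. For \'etale sheaves, Saito \cite{Sa93} computed $\varepsilon(X,\F)$ under tameness assumptions. Once singular supports and characteristic cycles were available (\cite{Be16}, \cite{Sa17}), Umezaki, Yang and Zhao \cite{UYZ} determined its variation under lisse twists, and Takeuchi \cite{Ta1} proved a microlocal product formula modulo roots of unity. The latter does not see the signs of functional equations, or the roots of unity of $p$-power order produced by wild ramification. Here we prove an exact form of Beilinson's factorization for the following class of $1$-forms.

\begin{defi}\label{closed} A $1$-form on a smooth $k$-scheme is \emph{indefinitely closed} if it is closed, its image under the Cartier operator is closed, and so on.
\end{defi}

These are the sections of the sheaf $Z_\infty\Omega^1$ of (\cite{Il79}, 0.2). They are stable under linear combinations and pullbacks. They include exact forms, the forms $d\log u$, all forms on curves, and invariant forms on commutative algebraic groups. They also include all global $1$-forms on a smooth proper scheme which lifts to $W_2(k)$, since every such form is closed by \cite{DI}.

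A point $x$ is \emph{characteristic} for $\omega$ if $\omega(x)$ belongs to $SS(\F)$. A \emph{datum} $(X,Z,\F,\omega)$ consists of a smooth quasi-projective $k$-scheme $X$, a closed subset $Z$ which is proper over $k$, an object $\F$ of $D^b_c(X,\Lambda)$, and an indefinitely closed $1$-form $\omega$ on $X\setminus Z$ with finitely many characteristic points. Nothing is assumed about the behaviour of $\omega$ along $Z$. Our main result is the following.

\begin{teo}\label{main} Fix a non trivial additive character of $\mathbb{F}_p$. To every datum one can attach, without further choice, a character $\varepsilon_Z(\F,\omega):G_k\to\Lambda^\times$, in such a way that:
\begin{enumerate}
\item it is multiplicative for distinguished triangles in $\F$ and for disjoint unions in $Z$, and it commutes with extensions of the perfect field $k$;
\item if $h:X'\to X$ is a quasi-projective \'etale morphism which maps $Z'=h^{-1}(Z)$ isomorphically onto $Z$, then $\varepsilon_{Z'}(h^*\F,h^*\omega)=\varepsilon_Z(\F,\omega)$;
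\item if $Z'\supset Z$ is closed in $X$ and proper over $k$, then
$$
\varepsilon_{Z'}(\F,\omega)=\varepsilon_Z(\F,\omega)\prod_x\varepsilon_{\{x\}}(\F,\omega),
$$
where $x$ runs over the characteristic points in $Z'\setminus Z$;
\item if $Z=X$, then $\varepsilon_Z(\F,\omega)=\varepsilon(X,\F)$;
\item if a rational point $x$ is an isolated characteristic point of $df$, for a function $f:X\to\A^1_k$, then
$$
\varepsilon_{\{x\}}(\F,df)=\varepsilon(\A^1_{(f(x))},\Phi_!,dt),
$$
where $\Phi_!$ is the extension by zero of the vanishing cycles $R\Phi_f(\F)_x$;
\item if $\omega$ is regular at an isolated characteristic point $x$, then $\varepsilon_{\{x\}}(\F,\omega')=\varepsilon_{\{x\}}(\F,\omega)$ for every indefinitely closed $\omega'$ which agrees with $\omega$ to high enough order at $x$.
\end{enumerate}
\end{teo}

In (1) and (3), the factor of a component is computed after removing the other components from $X$. The theorem is proved in Section \ref{proof}. Properties (1), (3) and (4) give at once:

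\begin{cor}[Product formula]\label{product} Let $X$ be smooth and projective, and let $\F$ be an object of $D^b_c(X,\Lambda)$. Let $\omega$ be an indefinitely closed $1$-form which is defined and has no characteristic point outside a closed subset $Z$. If $(Z_\alpha)_\alpha$ are the connected components of $Z$, then
$$
\varepsilon(X,\F)=\prod_\alpha\varepsilon_{Z_\alpha}(\F,\omega).
$$
\end{cor}

Thus $\varepsilon(X,\F)$ is determined by any neighbourhood of $Z$ in the sense of (2), and it is trivial if $Z$ is empty. On a curve, our local factors agree with the classical ones for virtual sheaves of generic rank $0$, cf. \ref{curves}. Given the case of the constant sheaf, Corollary \ref{product} is then the formula of Deligne and Laumon.

On an abelian variety $X$, the singular support has the same dimension as $H^0(X,\Omega^1)$. It is therefore quasi-finite over a dense open subset of that space, and we obtain a formula indexed by points:

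\begin{cor} Let $\F$ be a constructible complex on an abelian variety $X$. Every invariant form $\omega$ in some dense open subset of $H^0(X,\Omega^1)$ has finitely many characteristic points $x$, and $\varepsilon(X,\F)=\prod_x\varepsilon_{\{x\}}(\F,\omega)$.
\end{cor}

\subsection{} Beilinson's topological theorem does not require the form to be closed. In characteristic $p$, forms which are not closed meet an obstruction. Recall that on a curve, $u\mapsto\varepsilon(X_{(x)},\F,u\omega)/\varepsilon(X_{(x)},\F,\omega)$ is a homomorphism (\cite{De73}, \S5). The next result shows that no extension of our factors to all $1$-forms can both satisfy this rule and be invariant under isomorphisms.

\begin{teo}\label{nogo} Let $k=\mathbb{F}_p$, and let $\Ow$ be the henselian local ring of $\A^3_k$ at the origin. There are a sheaf $\F$ on $\A^3_k$ and a coordinate $s$, such that $0$ is an isolated characteristic point of $ds$ and no homomorphism $\delta$ defined on $\Ow^\times$ has both of the following properties:
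\begin{enumerate}
\item it is invariant under the automorphisms of $\Ow$ which preserve $s$ and the isomorphism class of $\F$;
\item $\delta(u)=\varepsilon_{\{0\}}(\F,u\,ds)/\varepsilon_{\{0\}}(\F,ds)$ whenever $u$ is a polynomial in $s$.
\end{enumerate}
\end{teo}

We do not know whether some extension violating that rule exists. The hypothesis $p\neq2$ in Theorem \ref{main} is necessary, cf. \ref{two}. Our results are identities between Galois characters; we do not construct the homotopy in the $K$-theory spectrum that Beilinson obtains in topology.

\subsection{} Here is the plan of the proof. Section \ref{prelim} collects facts on residues and on Witt vectors. To any finite order, an indefinitely closed form is the differential $Da$ of a Witt vector $a$, in the sense of Serre.

Section \ref{nearby} is a stationary phase argument. We twist $\F$ by the Artin-Schreier-Witt sheaf of $\lambda a$ and let $\lambda$ tend to infinity. The nearby cycles are supported on the characteristic points of $Da$, and at an isolated one they only involve a finite jet of $a$, of order independent of the length of $a$. For Witt vectors of length one, these nearby cycles go back to Laumon, and they are used in \cite{Ta2} and \cite{Abe}. The dependence of vanishing cycles on jets was studied on surfaces by Zhou \cite{Zh}.

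In Section \ref{isolated}, we define the factor of an isolated point as the constant term in $\lambda$ of the determinant of these nearby cycles. The main point is that it depends only on $Da$. This comes from a second order estimate, in the spirit of the theorem of Deligne and Henniart \cite{DH}. We also prove continuity in families, following the method used by Takeuchi \cite{Ta2} for exact forms.

Section \ref{pencils} proves the product formula for the forms $\eta=d\log(s_1/s_0)$ given by general pencils. In Section \ref{proof}, we define $\varepsilon_Z(\F,\omega)$ by following the characteristic points of $\omega+c\eta$ as $c$ varies, and by summing residues at the places where they fall into $Z$. The product formula then comes from reciprocity on the $c$-line, and the independence of $\eta$ comes from Kato's reciprocity law on a surface. Section \ref{last} treats curves and proves Theorem \ref{nogo}.

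\subsection{Conventions and notation}\label{conv} We extend the given additive character to a faithful character $\psi:\mathbb{Q}_p/\Z_p\to\Lambda^\times$. The singular support of a $\overline{\Z}_\ell$-complex is that of its derived reduction; $\overline{\mathbb{Q}}_\ell$-complexes are treated by choosing a lattice. All our constructions commute with change of coefficients, and the auxiliary integers and pencils can be chosen in terms of the reduction of $\F$. In the proofs we therefore work with complexes of finite tor-dimension over a finite local ring, still denoted by $\Lambda$, to which we adjoin $p$-power roots of unity as needed.

Throughout, $C\subset T^*X$ is a closed conical subset which contains $SS(\F)$ and has dimension at most $\dim X$, cf. \cite{Be16}. Characteristic points are taken with respect to $C$. A closed point is \emph{isolated} for a form if no other point in some neighbourhood is characteristic. A smooth subscheme $W$ is \emph{transversal} if no nonzero conormal vector of $W$ lies in $C$. In that case $C_{|W}\to T^*W$ is finite, and its image $C_W$ contains $SS(\F_{|W})$. Characteristic points \emph{on $W$} are those of the restricted form with respect to $C_W$.

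We freely replace base fields and base rings by purely inseparable extensions, which does not affect \'etale sheaves.

\section{Preliminaries}\label{prelim}

\subsection{} For a field $K$, let $R(K)$ be the set of pairs $(r,\chi)$, where $r$ is an integer and $\chi:G_K\to\Lambda^\times$ is a character. It is a ring for the operations
$$
(r,\chi)+(r',\chi')=(r+r',\chi\chi'),\qquad (r,\chi)(r',\chi')=(rr',\chi^{r'}\chi'^{\,r}).
$$
A perfect complex $M$ with an action of $G_K$ has a class $[M]=(\mathrm{rk}\,M,\det M)$ in $R(K)$. Induction and restriction of representations descend to these rings, and they satisfy the Mackey and projection formulas. Classes of rank $\pm1$ are units. We set $\Lb=[\Lambda(-1)]$.

\subsection{}\label{constant} Let $A$ be a regular domain of characteristic $p$, with perfection $A'$, and let $\chi$ be a character of finite order of $\pi_1(A((\mu)))$. We define its \emph{constant term} $\ct_\mu(\chi)$, a character of $\pi_1(A)$, by treating the two parts of $\chi$ separately.

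By Abhyankar's lemma, the prime-to-$p$ part of $\chi$ is $\chi_0\cdot\kappa(\mu)$. Here $\chi_0$ comes from $\pi_1(A)$, $\kappa$ is a homomorphism from some $\Z/n(1)$ to $\Lambda^\times$ over $A$, and $\kappa(u)$ denotes the image under $\kappa$ of the Kummer class of $u$. The constant term of this part is $\chi_0$.

The $p$-primary part is given by a Witt vector $w$ of some length $m$, modulo the image of $\Fr-1$. After perfection, $w$ has a unique expansion $\sum_j w_j[\mu^j]$ with $w_j\in W_m(A')$, where the exponents $j\in\Z[1/p]$ are bounded below and have bounded denominators. The constant term of this part is the class of $w_0$.

The constant term commutes with base change in $A$ and with the substitutions $\mu=\nu^n$ for $n\geq1$. For $u\in A^\times$, pulling $\chi$ back by $\mu\mapsto u\mu$ multiplies its constant term by $\kappa(u)$. When $A=K$ is a field, we get a ring homomorphism $\ct_\mu:R(K((\mu)))\to R(K)$ which preserves ranks. It commutes with induction from finite extensions of $K$, and it is the specialization map on unramified classes.

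\subsection{}\label{kato} We use Kato's complexes in dimension at most $2$. For a $k$-scheme of finite type, or a henselization of one, the groups $H^{j+1}(k(y),\Lambda^\times(j))$ attached to its points $y$ of dimension $j$ form a complex under the residue maps (\cite{Ka}, \S1). This complex is covariant for proper morphisms \cite{JSS}. Both facts include the $p$-part. They also hold for the Milnor $K$-groups $K_j(k(y))$, which account for the ranks. We normalize signs so that the next lemma holds for unramified characters.

\begin{lem}\label{residue} For a character $\chi$ of $k((c))$, the residue of $\chi\cup(-c)$ is $\ct_c(\chi)$. Let $k'$ be a function field in one variable over $k$, or a henselization of one. For a character $\chi$ of $k'((c))$ and $u\in k'^\times$, the residue of $\chi\cup\{-c,u\}$ is $\ct_c(\chi)\cup u$.
\end{lem}

The character $\chi$ is the product of an unramified character, of some $\kappa(c)$, and of a character $\chi_-$ given by a Witt vector whose coordinates are polynomials in $c^{-1}$ without constant term. The last two have trivial constant term. The second contributes no residue because $\{c,-c\}=0$. The character $\chi_-$ is unramified on $\Pb^1\setminus\{0\}$ and trivial at $\infty$. All the residues of its class away from $0$ therefore vanish, and so does the residue at $0$, by reciprocity on $\Pb^1$.

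\subsection{}\label{recip} Let $v$ be a place of $K=k(c)$, with henselization $K_v$. For $e=(r,\chi)$ in $R(K_v)$, the residues of $r\cdot(-c)$ and of $\chi\cup(-c)$ form a class in $R(k(v))$. We denote by $\partial_v(e)\in R(k)$ the induced class. By Lemma \ref{residue},
$$
\partial_0=\ct_c,\qquad\partial_\infty=-\ct_{1/c}.
$$
For $v\neq0,\infty$, the map $\partial_v$ takes values of rank $0$ and kills unramified classes. The reciprocity law reads
\begin{equation}\label{reciprocity}
\sum_v\partial_v(e)=0\qquad\text{for }e\in R(K).
\end{equation}

\subsection{}\label{witt} For an $\mathbb{F}_p$-algebra $A$, let $\CW(A)$ be the colimit of the groups $W_n(A)$ along the Verschiebung. Its elements are called covectors. Let $(f)_i$ be the image of $[f]\in W_{i+1}(A)$. Every covector is uniquely a finite sum $a=\sum_{i\geq0}(a_i)_i$. We denote by $\Lc(a)$ the rank one sheaf deduced by $\psi^{-1}$ from the Artin-Schreier-Witt torsor of $a$, and we write $\Lc(f)$ for $\Lc((f)_0)$. Then $\Lc(a+b)\simeq\Lc(a)\otimes\Lc(b)$ and $\Lc(\Fr\, a)\simeq\Lc(a)$.

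If $A$ is an algebra over a perfect ring and $\lambda$ belongs to that ring, we set
$$
\lambda*a=\sum_i(\lambda^{1/p^i}a_i)_i,\qquad Da=\sum_i a_i^{p^i-1}da_i .
$$
On $W_{n+1}(A)$, the first operation is multiplication by $[\lambda^{1/p^n}]$. The second is Serre's homomorphism \cite{Se}. Both are additive, and
$$
D(\lambda*a)=\lambda Da,\qquad D(\Fr\, a)=0,\qquad\Fr(\lambda*a)=\lambda^p*\Fr\, a .
$$

\begin{lem}\label{approx} Let $\omega_1,\dots,\omega_r$ be indefinitely closed forms on a smooth $k$-scheme. Every point has an affine neighbourhood $X$ with the following property. Let $A$ be a perfect $k$-algebra, let $\theta$ be an $A$-linear combination of the $\omega_j$, and let $T\subset X_A$ be a closed subscheme which is finite over $A$. Then there is a covector $a$ on $X_A$ such that $Da\equiv\theta$ modulo the ideal of $T$.
\end{lem}

We first recall Raynaud's description of these forms, cf. (\cite{Il79}, 0.2.5). The Cartier operator does not increase pole orders on a normal compactification. The iterates of the $\omega_j$ therefore span a finite dimensional space which is stable under it. Over a finite Galois extension $k'$ of $k$, this space is spanned by forms killed by a power of the Cartier operator and by forms fixed by it. On a small enough affine neighbourhood, the former are of the form $Da$ and the latter of the form $d\log u$.

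By Cayley-Hamilton, $u^{-1}$ agrees on $T_{k'}$ with a polynomial in $u$ over $A\otimes k'$. If $j=p^ij'$ with $j'$ prime to $p$, then $D(\lambda*(u^{j'})_i)=j'\lambda u^{j-1}du$. This proves the lemma over $k'$. To descend to $k$, apply it to $\lambda\theta$, where $\lambda\in k'$ has trace $1$, and add the Galois conjugates of the resulting covector.

\begin{lem}\label{monomial} Let $x$ be a rational point of a smooth $k$-scheme, with maximal ideal $\m$, and let $N\geq1$. Let $\CW_N$ be the group of covectors $b$ over the local ring at $x$ such that $b_i^{p^i}\in\m^{N+1}$ for all $i$. A covector $b$ satisfies $Db\in\m^N\Omega^1$ if and only if it belongs to $\Fr(\CW)+\CW_N$.
\end{lem}

The set $\CW_N$ is a group because the Witt addition polynomials are isobaric, and the condition is clearly sufficient. Conversely, choose local coordinates $x_1,\dots,x_d$. Carries only affect smaller indices. By descending induction on $i$, we can thus write $b$ modulo $\CW_N$ as a sum of terms $(c_{i\alpha}x^\alpha)_i$, with $c_{i\alpha}\in k$ and $p^i|\alpha|\leq N$. If $p$ divides $\alpha$, the term lies in the image of $\Fr$. Otherwise its image under $D$ is $c_{i\alpha}^{p^i}x^{p^i\alpha}d\log x^\alpha$. These images have distinct multidegrees, and they vanish to order less than $N$ unless $c_{i\alpha}=0$. Hence all such $c_{i\alpha}$ vanish when $Db\in\m^N\Omega^1$.

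\section{Nearby cycles and Witt vectors}\label{nearby}

\subsection{}\label{ula} We write ULA for ``universally locally acyclic''. A \emph{test ring} is a valuation ring $V$ over $k$ with algebraically closed fraction field. Let $j$ be the inclusion of the generic fiber in a separated $V$-scheme of finite presentation. For $\G$ on the generic fiber, we denote by $\Psi\G$ the restriction of $Rj_*\G$ to the closed fiber. This commutes with proper direct images and smooth pullbacks. We use the following facts.
\begin{enumerate}
\item[(a)] A constructible complex is ULA if and only if, after every base change to a test ring of rank $1$, its restriction to the closed fiber maps isomorphically to $\Psi$ of its generic fiber. Over any test ring, $Rj_*$ is an equivalence from constructible complexes on the generic fiber to ULA complexes. A ULA complex over a filtered colimit of rings comes from a ULA complex over one of them (\cite{HS}, 1.6--1.8).
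\item[(b)] Let $\G$ be ULA for $f:Y\to T$. If $\mathcal{M}$ is ULA for $T\to S$, then $\G\otimes f^*\mathcal{M}$ is ULA over $S$. If $T$ is a $V$-scheme and $\mathcal{M}$ lives on its generic fiber, then $Rj_*(\G\otimes f^*\mathcal{M})\simeq\G\otimes f^*Rj_*\mathcal{M}$. In particular $\Psi(\G\otimes f^*\mathcal{M})=0$ if $\G$ vanishes on the closed fiber. See (\cite{SGA}, Th. finitude, Appendice, 2.7 and 2.10) and (\cite{HS}, \S3).
\item[(c)] The extension by zero of $\Lc(t/\mu)$ to the $(t,\mu)$-plane is ULA over the $\mu$-line (\cite{La87}, 1.3.1.2). By a linear change of variables, the extension by zero of $\Lc(\zeta\cdot z)$ to $\Pb^d_z\times\A^d_\zeta$ is ULA over $\Pb^d_z$.
\end{enumerate}

In this section $X$ is affine. We replace $\F$ and $C$ by their direct images under a closed immersion into an affine space, and we lift covectors coordinate by coordinate. This changes neither the characteristic points nor the nearby cycles. We thus assume that $X=\A^d_k$. We fix generators $g_1,\dots,g_n$ of the ideal of $C$ in $T^*X=\A^{2d}_k$. For a point $(y,\xi)$ with coordinates in a test ring, we set $|g(y,\xi)|=\max_i|g_i(y,\xi)|$.

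For $y,\xi\in V^d$ and a nonzero element $\rho$ of the maximal ideal of $V$, consider the complex
$$
\G(y,\xi,\rho)=\F(y+\rho^2z)\otimes\Lc(\xi\cdot z/\rho)
$$
on the generic fiber of $\A^d_V$. Here $z$ is the coordinate, and the first factor is the pullback of $\F$ by $z\mapsto y+\rho^2z$.

\begin{lem}\label{ball} Let $V$ be a test ring of any rank. If $|g(y,\xi)|=1$, then $\Psi\G(y,\xi,\rho)=0$.
\end{lem}

By definition of the singular support, the morphism $(x,\xi)\mapsto(\xi\cdot x,\xi)$ is ULA outside $C$ for the pullback of $\F$. By (b) and (c), the extension by zero of $\F\otimes\Lc(\xi\cdot x/\mu)$ is ULA over the space of pairs $(\xi,\mu)$ wherever $(x,\xi)\notin C$. Let $\bar y$ be the reduction of $y$. By (b), the nearby cycles of the complex
$$
\Hc=\F\otimes\Lc\bigl((\xi+\rho\zeta)\cdot(x-y)/\rho^3\bigr)
$$
on $X_V\times\A^d_\zeta$ vanish along $\{\bar y\}\times\A^d_\zeta$.

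Let $Y\subset X_V\times\Pb^d$ be defined by $[x-y:\rho^2]=[z:z_0]$. It is proper over $X_V$ and has the same generic fiber. Its fiber over $\bar y$ is $\Pb^d$, and its chart $z_0=1$ is $\A^d_V$, with $x=y+\rho^2z$. On the generic fiber, $\Hc=\G(y,\xi,\rho)\otimes\Lc(\zeta\cdot z)$. By (b) and (c), the nearby cycles of $\Hc$ along $\Pb^d\times\A^d_\zeta$ are the extension by zero of $\Psi\G(y,\xi,\rho)\otimes\Lc(\zeta\cdot z)$. Pushing forward to $X_V\times\A^d_\zeta$, we find that the Fourier transform of $\Psi\G(y,\xi,\rho)$ is zero. The lemma follows by Fourier inversion.

\begin{lem}\label{uniform} There is an integer $M\geq1$ such that $\Psi\G(y,\xi,\rho)=0$ for every test ring and every $(y,\xi,\rho)$ with $|\rho|<|g(y,\xi)|^M$.
\end{lem}

Otherwise, choose a counterexample $(V_M,y_M,\xi_M,\rho_M)$ for each $M$. Let $(V,y,\xi,\rho)$ be their ultraproduct for a non principal ultrafilter. Then $V$ is a test ring, and $|\rho|<|g(y,\xi)|^M$ for all $M$. Some $g_i(y,\xi)$ therefore lies outside the prime ideal $\mathfrak{p}=\sqrt{\rho V}$. By Lemma \ref{ball} applied to $V_{\mathfrak{p}}$, the ULA complex $\Hc=Rj_*\G(y,\xi,\rho)$ vanishes on the fiber over $\mathfrak{p}$. By (a) applied to $V/\mathfrak{p}$, it vanishes on the closed fiber.

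By (a) again, $\Hc$ comes from a ULA complex over a finitely generated $k$-subalgebra $A$ of $V$ containing $\rho$ and the coordinates of $y$ and $\xi$. Let $\mathfrak{q}\subset A$ be the trace of the maximal ideal of $V$. After enlarging $A$, this complex vanishes over $A/\mathfrak{q}$, and it is isomorphic to $\G(y,\xi,\rho)$ over $A[1/f]$ for some nonzero multiple $f$ of $\rho$.

Since $A$ is finitely presented, its inclusion in $V$ comes from homomorphisms $A\to V_M$, defined for almost all $M$. For almost all $M$, these send $(y,\xi,\rho)$ to $(y_M,\xi_M,\rho_M)$, send $f$ to a nonzero element, and send $\mathfrak{q}$ into the maximal ideal. Then $\G(y_M,\xi_M,\rho_M)$ has a ULA extension which vanishes on the closed fiber. By (a), this is a contradiction.

\begin{prop}\label{average} Let $V$ be a test ring of rank $1$, let $\mu=\rho^3$ be a nonzero element of its maximal ideal, and let $a$ be a covector on $X_V$. Let $Y\to X_V$ be a separated morphism of finite presentation which is an isomorphism on generic fibers. Assume that the action $y\mapsto y+\rho^2z$ of $\mathbb{G}_a^d$ lifts to $Y$. Let $Y'$ be an open subset of $Y$ such that
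$$
|\rho|<|g(y,Da(y))|^M
$$
for every test ring $V'$ of rank $1$ dominating $V$ and every $y\in Y'(V')$. Then $\Psi(\F\otimes\Lc(\mu^{-1}*a))$ vanishes on $Y'$.
\end{prop}

There are universal polynomials $P_j$ such that
$$
(A+B)_i-(A)_i=\sum_{j\leq i}(P_j(A,B))_{i-j}.
$$
Ghost components show that $P_j\equiv A^{p^j-1}B$ modulo $B^2$. Take $A=a_i(y)$ and $B=a_i(y+\rho^2z)-a_i(y)$, and apply $\mu^{-1}*$. The terms with $j<i$ become divisible by $\rho^{2-3/p}$, so they are integral. The term with $j=i$ becomes $A^{p^i-1}da_i(y)\cdot z/\rho$ plus a multiple of $\rho$. Hence
\begin{equation}\label{linear}
\mu^{-1}*a(y+\rho^2z)=\mu^{-1}*a(y)+(Da(y)\cdot z/\rho)_0+b,
\end{equation}
where $b$ is a covector on $Y\times\A^d$.

Let $\G$ be the extension by zero to $Y'\times\A^d$ of $\G(y,Da(y),\rho)$, where $y$ is now the universal point. We check by (a) that $\G$ is ULA over $Y'$. If $\rho$ maps to $0$ in the test ring, the pullback of $\G$ vanishes. If $\rho$ maps to a unit, the pullback is a lisse twist of the constant family $\F$, up to an affine change of coordinates. In the remaining case, Lemma \ref{uniform} applies.

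Let $m:Y\times\A^d\to Y$ be the action. By \eqref{linear}, the complex $m^*(\F\otimes\Lc(\mu^{-1}*a))$ is the tensor product of $\G$, of a sheaf coming from the generic fiber of $Y$, and of a sheaf which is lisse on $Y\times\A^d$. By (b), its nearby cycles vanish on $Y'\times\A^d$. Since $m$ is smooth, the conclusion follows by restricting to $z=0$.

\begin{cor}\label{family} Let $B$ be a noetherian affine $k$-scheme, let $\mu$ be a function on $B$, and let $a$ be a covector on the product of $X$ with the perfection of $B$. Let $\Kc$ be the extension by zero to $X\times B$ of $\F\otimes\Lc(\mu^{-1}*a)$.
\begin{enumerate}
\item The complex $\Kc$ is ULA over $B$ outside the closed set $T$ where $\mu=0$ and $Da\in C$.
\item Assume that $B$ is henselian local, that $\mu$ vanishes at its closed point, and that $x$ is a rational point of the closed fiber which is isolated for $Da$. Then the direct image of $\Kc$ under $(X\times B)_{(x)}\to B$ restricts on $B[1/\mu]$ to a locally constant perfect complex $\Vc_x(a,\mu)$. Its formation commutes with local base change.
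\item In the situation of $(2)$, let $t$ be a geometric point of $B$ where $\mu$ vanishes. The pullback of $\Vc_x(a,\mu)$ to $B_{(t)}[1/\mu]$ is the direct sum of the complexes $\Vc_y(a,\mu)$, over the points $y$ of $T$ above $t$ which specialize to $x$.
\end{enumerate}
\end{cor}

We check (1) on test rings of rank $1$. This is clear if $\mu$ maps to zero or to a unit. Otherwise we apply Proposition \ref{average} to $Y=X_V$ and to the complement $Y'$ of $T$. In (2), the set $T$ is quasi-finite over $B$ near $x$ and lies above $\mu=0$, where $\Kc$ vanishes. Thus (2) and (3) are special cases of (\cite{Sa17}, 2.8 and 2.9), which rest on \cite{Or}.

\subsection{}\label{potential} Let $a$ be a covector on $X$, and let $x$ be a rational point which is isolated for $Da$. Taking $B=\Spec(k[[\mu]])$, we set
$$
e_x(\F,a)=\ct_\mu[\Vc_x(a,\mu)]\in R(k).
$$

\begin{prop}\label{jet} Let $x$ be a rational point which is isolated for a $1$-form $\omega$. For every large enough $N$, we have $e_x(\F,a+b)=e_x(\F,a)$ for all covectors $a$ and $b$ such that $Da\equiv\omega$ modulo $\m^N$ and $b\in\CW_N$.
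\end{prop}

We may assume that $x=0$. The ideal of the local ring at $0$ generated by the functions $g_i(y,\omega(y))$ contains $\m^h$ for some $h\geq1$. This ideal does not depend on how $\omega$ was lifted to the affine space. Take $N>3hM$. By Nakayama's lemma, the forms $Da$ and $D(a+b)$ give the same ideal as $\omega$. Hence $|g(y,Da(y))|\geq|y|^h$ for all integral points $y$ of some Zariski neighbourhood $U$ of $0$, and likewise for $a+b$.

Put $\mu=r^N$, and let $V$ be the integral closure of $k[[r]]$ in an algebraic closure of $k((r))$. Let $Y\subset X_{k[[r]]}\times\Pb^d$ be defined by $[y:r]=[w:w_0]$, and let $o$ be the point $w=0$ of its closed fiber. Since $r$ divides $\rho^2=\mu^{2/3}$, the translations by $\rho^2z$ lift to $Y_V$. Let $Y'$ be the preimage of $U$ in $Y_V$, with the point $o$ removed. Its integral points satisfy $|y|\geq|r|$, so that
$$
|g(y,Da(y))|^M\geq|\mu|^{hM/N}>|\rho|.
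$$
By Proposition \ref{average} and proper base change, the restriction of $\Vc_0(a,\mu)$ to $k((r))$ is the stalk at $o$ of the nearby cycles on $Y$. The same holds for $a+b$.

In the chart $y=rw$, the coordinates of $\mu^{-1}*b$ are integral and vanish modulo a root of $r$. Thus $\Lc(\mu^{-1}*b)$ is trivial on the henselization of $Y$ at $o$. The two complexes are therefore isomorphic over $k((r))$, and they have the same constant term.

\section{Isolated characteristic points}\label{isolated}

We first show that $e_x(\F,a)$ depends only on $Da$. This is where the hypothesis $p\neq2$ is essential.

\begin{prop}\label{frobenius} In the situation of \ref{potential}, we have $e_x(\F,a+\Fr\, b)=e_x(\F,a)$ for every covector $b$.
\end{prop}

Put $q=1-1/p$. For any covector $b$,
\begin{equation}\label{slow}
\Lc(\mu^{-1}*\Fr\, b)\simeq\Lc(\mu^{-1/p}*b)=\Lc(\mu^{-1}*(\mu^q*b)).
\end{equation}
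So we must compare the specializations at $\sigma=0$ and at $\sigma=\mu^q$ of the complex $\Vc_x(a+\sigma*b,\mu)$ on $k[[\mu,\sigma]][1/\mu]$. They have the same rank. By \ref{constant}, their determinants have the same prime-to-$p$ part. Let $\delta(\mu,\sigma)$ be the $p$-primary part of the determinant of $\Vc_x(a+\sigma*b,\mu)$.

Consider more generally a character of $p$-power order on $k[[\mu,s_1,\dots,s_n]][1/\mu]$. Expand a Witt vector which represents it in Teichm\"uller monomials, with coefficients $w_\alpha\in W_m(k)$ and exponents $\alpha\in\Z[1/p]^{n+1}$. If the exponent of $\mu$ in $\alpha$ is negative, then
$$
c_\alpha=\sum_{h\in\Z}\Fr^{-h}(w_{p^h\alpha})
$$
is a finite sum. It vanishes on the image of $\Fr-1$, so it depends only on the character. We say that $\alpha$ \emph{occurs} if $c_\alpha\neq0$.

The constant terms of $\delta(\mu,\mu^q)$ and $\delta(\mu,0)$ differ by the sum of the $c_{(j,i)}$ with $i>0$ and $j=-qi$, taken over representatives modulo $p^{\Z}$. It is thus enough to show that no such exponent occurs in $\delta$.

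Let $\nu$ be a new variable. The Witt vector $[1+\nu]-1-[\nu]$ is divisible by $p$ over $k[\nu^{1/p^\infty}]$, and multiples of $p$ in $\CW$ lie in the image of $\Fr$. Hence there is a covector $b'$, depending on $\nu$, such that
$$
(1+\nu)*a=a+\nu*a+\Fr\, b'.
$$
Let $\Delta(\mu,\sigma,\nu,\tau)$ be the $p$-primary part of the determinant of
$$
\Vc_x(a+\sigma*b+\nu*a+\tau*b',\mu)
$$
on $k[[\mu,\sigma,\nu,\tau]][1/\mu]$. We compare kernels after three local base changes, using \ref{family}(2).

After the substitution $\sigma=\mu s$, the term $\sigma*b$ contributes the factor $\Lc(s*b)$, which is trivial on the henselization at $x$. Thus $\Delta(\mu,\mu s,\nu,\tau)=\Delta(\mu,0,\nu,\tau)$. For the same reason, $\Delta(\mu,\sigma,\mu s,\mu s')=\Delta(\mu,\sigma,0,0)$. Both substitutions are injective on exponents. Hence any exponent $(j_0,i,u,v)$ occurring in $\Delta$ with $i>0$ and $u>0$ satisfies
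\begin{equation}\label{bounds}
j_0\geq-i\qquad\text{and}\qquad j_0\geq-u-v.
\end{equation}
Thirdly, the definition of $b'$ and \eqref{slow} give
\begin{equation}\label{scaling}
\delta\Bigl(\frac{\mu}{1+\nu},\frac{\sigma}{1+\nu}\Bigr)=\Delta(\mu,\sigma,\nu,\mu^q).
\end{equation}

Assume that $(j,i)$ occurs in $\delta$, with $i>0$ and $j=-qi$. Write $i+j=i/p$ as $un$, where $u\in p^{\Z}$ and $n$ is a positive integer prime to $p$. Then $u\leq i/p$. The coefficient of $[\nu^u]$ in $[(1+\nu)^{-i-j}]$ is congruent to $-n$ modulo $p$, so it is a unit. Therefore $(j,i,u)$ occurs in the left side of \eqref{scaling}. Some exponent $(j_0,i,u,v)$ with $j=j_0+qv$ must then occur in $\Delta$. By \eqref{bounds},
$$
-qi=j\geq j_0+q(-j_0-u)=\frac{j_0}{p}-qu\geq-\frac{(1+q)i}{p}.
$$
This means $p-1\leq2-1/p$, which is false for $p\geq3$.

\begin{defi}\label{local} Let $\omega$ be an indefinitely closed form on a smooth $k$-scheme $X$, and let $x$ be a closed point which is isolated for $\omega$. If $x$ is rational, we set $e_x(\F,\omega)=e_x(\F,a)$, where $a$ is any covector near $x$ such that $Da$ agrees with $\omega$ to high enough order at $x$. In general we make this construction over $k(x)$, and we induce the result to $R(k)$.
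\end{defi}

Such an $a$ exists by Lemma \ref{approx}. The result does not depend on it, by Lemma \ref{monomial} and Propositions \ref{jet} and \ref{frobenius}. Another extension of the additive character of $\mathbb{F}_p$ would replace $a$ by $na$, with $n\equiv1$ modulo $p$, which does not change $Da$.

The class $e_x(\F,\omega)$ is additive in $\F$, depends only on the henselization of $(X,\F,\omega)$ at $x$, and vanishes if $\omega(x)\notin SS(\F)$. Its restriction to an extension of $k$ is the sum of the classes of the points above $x$. If $x$ is rational, twisting $\F$ by a lisse sheaf $\G$ multiplies it by $[\G_x]$. Over an imperfect extension of $k$, we define it by passing to the perfect closure.

\begin{prop}\label{rules} In the following, $x$ and $y$ are rational points and all forms are indefinitely closed.
\begin{enumerate}
\item If $x$ and $y$ are isolated for $\omega$ and $\omega'$, then
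$$
e_{(x,y)}(\F\boxtimes\F',\omega+\omega')=e_x(\F,\omega)\,e_y(\F',\omega').
$$
\item Let $f:X\to Y$ be a proper morphism of smooth schemes, and let $\omega$ be a form on $Y$ such that $f^*\omega$ has finitely many characteristic points. Then $e_y(Rf_*\F,\omega)$ is the sum of the classes of $(\F,f^*\omega)$ at the characteristic points above $y$.
\item Let $f:X\to\A^1$ vanish at $x$, with $x$ isolated for $df$. Let $\omega$ be a form near $0\in\A^1$ which does not vanish at $0$. Then $e_x(\F,f^*\omega)=e_0(\Phi_!,\omega)$, where $\Phi=R\Phi_f(\F)_x$.
\item Let $H=\{s=0\}$ be a smooth transversal divisor, and let $x\in H$ be isolated for $\omega$ on $H$. On $X\times\A^1$, with second coordinate $w$, we have
$$
\sum_w e_{(x,w)}(\F\boxtimes\Lambda,\omega+d(ws))=\Lb\,e_x(\F_{|H},\omega_{|H}).
$$
\end{enumerate}
\end{prop}

In (4), the characteristic points are given by $s=0$ and $\omega+w\,ds\in C$. Those above $x$ are isolated and finite in number, since $C_{|H}\to C_H$ is finite. Each formula thus involves finitely many isolated points, and by approximation we may assume that $\omega=Da$, and similarly for $\omega'$. Then (1) is Gabber's K\"unneth formula for nearby cycles (\cite{Il94}, 4.7), and (2) is proper base change.

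For (3), let $\G$ be the direct image of $\F$ under $X_{(x)}\to\A^1_{(0)}$. Its formation commutes with base change (\cite{Sa17}, 2.8). By the projection formula, the complex $\Vc_x(f^*a,\mu)$ for $\F$ is the complex $\Vc_0(a,\mu)$ for $\G$. Now $\G$ is an extension of $\Phi_!$ by the constant complex $\F_x$, and the latter contributes nothing.

For (4), extend $\F\otimes\Lc(\mu^{-1}*(a+(ws)_0))$ by zero to $X\times\Pb^1$. Its direct image to $X$ is $\F_{|H}\otimes\Lc(\mu^{-1}*a)(-1)[-2]$. By proper base change, it is enough to show that its nearby cycles vanish at $(x,\infty)$. With $u=1/w$, the kernel is $\Lc((\mu u)^{-1}*(u*a+(s)_0))$. Since $ds(x)\notin C$, Corollary \ref{family}(1) shows that the extension by zero is ULA over the $(\mu,u)$-plane near this point. We conclude by \ref{ula}(b).

\subsection{}\label{centre} Let $K$ be a henselian valued field containing $k$, and let $y$ be a closed point of $X_K$. If $y$ extends to the valuation ring of $K(y)$, we call the image of the closed point the \emph{centre} of $y$. It is a closed point of the base change of $X$ to the residue field of $K$. We say that the centre lies in a subset of $X$ if its image in $X$ does.

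\begin{prop}\label{continuity} Let $\theta$ be a $k((t))$-linear combination of indefinitely closed forms on $X$.
\begin{enumerate}
\item If a closed point $y$ of $X_{k((t))}$ is isolated for $\theta$, then $\ct_t\,e_y(\F,t^n\theta)$ is independent of $n\in\Z$.
\item Assume that $\theta$ has coefficients in $k[[t]]$, with reduction $\theta_0$. Let $x$ be a closed point of $X$ which is isolated for $\theta_0$. Then $\theta$ has finitely many characteristic points $y$ with centre $x$. The class $\sum_ye_y(\F,\theta)$ in $R(k((t)))$ is unramified, and its specialization is $e_x(\F,\theta_0)$.
\end{enumerate}
\end{prop}

Multiplying $\theta$ by $t^n$ amounts to replacing $\mu$ by $t^{-n}\mu$. By \ref{constant}, this preserves the rank of $e_y(\F,\theta)$ and multiplies its determinant by a character $\kappa(t^{-n})$. This character has trivial constant term in $t$, whence (1).

In (2), we may assume that $x$ is rational. In the henselization of $X_{k[[t]]}$ at $x$, the condition $\theta\in C$ defines a closed subscheme which is finite over $k[[t]]$. Let $I$ be its ideal. By Lemma \ref{approx}, for any $N\geq2$ there is a covector $a$ with $Da\equiv\theta$ modulo $I^N$. By Nakayama's lemma, $Da$ and $\theta$ have the same characteristic points near $x$. For $N$ large, $a$ computes both $e_x(\F,\theta_0)$ and all the $e_y(\F,\theta)$.

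Now take the rank of $\Vc_x(a,\mu)$ on $k[[t]]((\mu))$, and the constant term in $\mu$ of its determinant. The latter is a character of $\pi_1(k[[t]])$. By \ref{family}(2) and (3), this pair restricts to $e_x(\F,\theta_0)$ at the closed point and to $\sum_ye_y(\F,\theta)$ at the generic point.

\section{Logarithmic pencils}\label{pencils}

\subsection{}\label{strata} A \emph{pencil} on $X$ is a line bundle with two sections $s_0,s_1$. We refer to it by its form $\eta=d\log(s_1/s_0)$. For $I\subset\{0,1\}$, let $H_I$ be the locus where the $s_i$ with $i\in I$ vanish, so that $H_\emptyset=X$. We set $H=H_0\cup H_1$. The \emph{strata} of $\eta$ are the $H_I$, and the strata of a pair of pencils $(\eta,\eta')$ are the $H_I\cap H'_J$. We always assume that the strata are smooth of the expected codimension and transversal. We use local trivializations to regard the $s_i$ as functions.

\begin{lem}\label{limit} Let $O$ be a valuation ring over $k$, let $c,c'\in O$, and let $\theta$ be a $1$-form on $X_O$ relative to $O$. Let $y\in X(O)$ be a point whose generic point lies outside $H\cup H'$ and is characteristic for $\theta+c\eta+c'\eta'$. Let $W=H_I\cap H'_J$ be the smallest stratum containing its centre $x$. Then $c/s_i(y)$ and $c'/s'_j(y)$ belong to $O$ for $i\in I$ and $j\in J$. In particular $c$ reduces to $0$ if $x\in H$, and $c'$ reduces to $0$ if $x\in H'$. Moreover $x$ is characteristic on $W$ for the reduction of $\theta+c\eta+c'\eta'$.
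\end{lem}

The value of the form at $y$ is the sum of an integral covector and of the terms $\pm(c/s_i(y))ds_i$ and $\pm(c'/s'_j(y))ds'_j$. Suppose that one of these coefficients is not integral. Dividing by the largest one and reducing gives a nonzero conormal vector of $W$ in $C$, which is excluded. Hence they are all integral, and reduction gives the last assertion.

\subsection{}\label{gauss} On $\Gm$, with coordinate $v$, the form $dv-c\,d\log v$ has a simple zero at $v=c$. Let $\gamma(c)\in R(k(c))$ be the class of the constant sheaf at this point. Put
$$
\beta_0=e_1(\Lambda,dv-d\log v),\qquad\beta_1=e_1(\Lambda,d\log v-dv),\qquad\beta_I=\prod_{i\in I}\beta_i .
$$
Rescaling $v$ gives $\gamma(c)=e_1(\Lambda,c(dv-d\log v))$. By \ref{continuity}(1), the constant term of $\gamma(c)$ is $\beta_0$ and that of $\gamma(-c)$ is $\beta_1$, both at $c=0$ and at $c=\infty$.

The class of the constant sheaf at any simple zero of a form on a curve has rank $-1$. Indeed, by \ref{continuity}(2) the rank is constant along a line of forms with the same $1$-jet, so we may assume that the form is a multiple of $d(z^2)$. The vanishing cycles of $z^2$ form a tame character, and its local Fourier transform has rank $1$ and sits in degree $1$ (\cite{La87}, 2.4.3). In particular $\beta_0$ and $\beta_1$ have rank $-1$.

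\begin{prop}\label{restriction} We have $\beta_0\beta_1=\Lb$ and $1+\Lb+\beta_0+\beta_1=0$.

Let $\theta$ be a $k[[c]]$-linear combination of indefinitely closed forms on $X$, with reduction $\theta_0$. Let $x$ be a closed point, and let $H_I$ be the smallest stratum of $\eta$ containing it. Assume that $x$ is isolated for $\theta_0$ on $H_I$ and is not characteristic for $\theta_0$ on any larger stratum. Then
$$
\ct_c\sum_ye_y(\F,\theta+c\eta)=\beta_I\,e_x(\F_{|H_I},\theta_{0|H_I}),
$$
where $y$ runs over the characteristic points outside $H$ with centre $x$.
\end{prop}

We may assume that $x$ is rational. Put $\epsilon_0=-1$ and $\epsilon_1=1$. We absorb into $\theta$ the terms $\epsilon_ic\,d\log s_i$ with $i\notin I$. On $X\times\Gm^I$, with coordinates $w_i$, consider the pullback of $\F$ and the regular form
$$
\Theta=\theta+\sum_{i\in I}\bigl(d(w_is_i)-\epsilon_ic\,d\log w_i\bigr).
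$$
Outside $H$ we can use the coordinates $v_i=w_is_i$, in which
$$
\Theta=\theta+c\sum_{i\in I}\epsilon_i\,d\log s_i+\sum_{i\in I}(dv_i-\epsilon_ic\,d\log v_i).
$$

Over $k((c))$, the characteristic points of $\Theta$ satisfy $w_is_i=\epsilon_ic$. They thus correspond to the characteristic points $y$ of $\theta+c\eta$ outside $H$. By \ref{rules}(1), their classes are $e_y(\F,\theta+c\eta)\prod_{i\in I}\gamma(\epsilon_ic)$.

At $c=0$, the form $\Theta$ extends to $X\times\A^I$. Its characteristic points above $x$ are given by $\theta_0+\sum w_ids_i\in C$. By the hypothesis on larger strata, they all lie in $\Gm^I$. By \ref{rules}(4), applied once for each $i\in I$, their classes add up to $\Lb^{|I|}e_x(\F_{|H_I},\theta_{0|H_I})$. If $y$ has centre $x$, then the $w_i$ are integral by Lemma \ref{limit}, so $(y,w)$ has one of these points as its centre. Proposition \ref{continuity}(2) now gives
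\begin{equation}\label{raw}
\Bigl(\ct_c\sum_ye_y(\F,\theta+c\eta)\Bigr)\prod_{i\in I}\beta_{1-i}=\Lb^{|I|}e_x(\F_{|H_I},\theta_{0|H_I}).
\end{equation}

For the constant sheaf on $\A^1$ and the form $dv+c\,d\log v$ at the origin, this reads $\beta_1\beta_0=\Lb$. Dividing \eqref{raw} by the units $\beta_{1-i}$ gives the formula. Finally, as $\beta_0$ and $\beta_1$ have rank $-1$, the relation $\beta_0\beta_1=\Lb$ says that $\det(\beta_0)\det(\beta_1)\det(\Lb)=1$. This is the second identity.

\begin{prop}\label{pencilformula} Let $X$ be projective, and let $\eta$ be a pencil with finitely many characteristic points $x$ in $X\setminus H$. Then
$$
\sum_xe_x(\F,\eta)=\sum_I\beta_I\,[R\Gamma(H_{I,\bk},\F)].
$$
\end{prop}

First let $\G$ be a complex on $\Pb^1$ which is lisse at $0$ and $\infty$. We recall Laumon's argument for the form $dt$. Extend $\G\otimes\Lc(\lambda t)$ by zero to $\Pb^1_t\times\Pb^1_\lambda$, and let $e\in R(k(\lambda))$ be the generic class of its direct image. The vanishing cycles along $t=\infty$ are those of the constant sheaf, tensored with $\G_\infty$. For the constant sheaf there are no other vanishing cycles, and the generic direct image is zero. Hence those along $t=\infty$ vanish for $\lambda\neq0$, including $\lambda=\infty$, and have class $-\Lb$ at $\lambda=0$. It follows that $e$ is unramified on $\Gm$, and that its constant terms at $\infty$ and at $0$ are the two sides of
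\begin{equation}\label{dt}
\sum_se_s(\G,dt)=[R\Gamma_c(\A^1_{\bk},\G)]-\Lb[\G_\infty].
\end{equation}
They are equal by \eqref{reciprocity}.

Next, apply \eqref{reciprocity} to the sum of the classes of $\G$ at the characteristic points of $dt+c\,d\log t$ on $\Gm$. These are the singular points $s$ of $\G$ and the point $t=-c$. The sum is unramified at $c\neq0,\infty$ by \ref{continuity}. At $c=0$, its constant term is $\sum_se_s(\G,dt)+\beta_1[\G_0]$. At $c=\infty$, it is $\sum_se_s(\G,d\log t)+\beta_1[\G_\infty]$. With \eqref{dt} and $1+\Lb+\beta_1=-\beta_0$, we get
\begin{equation}\label{dlog}
\sum_se_s(\G,d\log t)=[R\Gamma(\Pb^1_{\bk},\G)]+\beta_0[\G_\infty]+\beta_1[\G_0].
\end{equation}

Now let $X'$ be the blow-up of $X$ along $H_{\{0,1\}}$, and let $f=s_1/s_0:X'\to\Pb^1$. Since the strata are transversal, $f$ has no characteristic point, for the pullback of $\F$, on the exceptional divisor or above $0$ and $\infty$. We apply \eqref{dlog} and \ref{rules}(2) to $\G=Rf_*\F$. The fibers of $f$ above $\infty$ and $0$ are $H_0$ and $H_1$, and
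$$
[R\Gamma(X'_{\bk},\F)]=[R\Gamma(X_{\bk},\F)]+\Lb\,[R\Gamma(H_{\{0,1\},\bk},\F)].
$$
Since $\Lb=\beta_0\beta_1$, this is the required formula.

\begin{defi}\label{admissible} Let $(X,Z,\F,\omega)$ be a datum, and choose $C$ so that $\omega$ has finitely many characteristic points. A list of one or two pencils is \emph{admissible} if each of its strata $W$ satisfies the conditions below. Here the \emph{available} forms are $\omega$ and the forms of the list which have no pole along $W$.
\begin{enumerate}
\item The stratum $W$ is smooth of the expected codimension and transversal, and $\dim C_{|W}\leq\dim W$.
\item Every non trivial $\bk$-linear combination of the available forms has finitely many characteristic points on $W$.
\item For every nonempty set of available forms, their generic linear combination has no characteristic point on $W$ lying in a smaller stratum.
\end{enumerate}
A combination is considered only where all the forms with a nonzero coefficient are defined.
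\end{defi}

If $(\eta,\eta')$ is admissible, then $\eta$ is admissible on each $H'_J$, and $\eta'$ is admissible on each $H_I$.

\begin{lem}\label{bertini} Embed $X$ in a projective space, and let $\eta'$ be given by a general pair of forms of large degree. Then $\eta'$ is admissible. If $\eta$ is a given admissible pencil, then $(\eta,\eta')$ is admissible.
\end{lem}

We may assume that the sections separate $1$-jets at any three points. Let $W$ be a stratum of the old list, which is empty or consists of $\eta$. Let $\theta$ be a combination of the old forms available on $W$. It varies in a space of dimension at most $2$.

In (1), smoothness and the bound on the dimension follow from Bertini's theorem. A failure of transversality of $W\cap H'_J$ is described by a point $(x,\xi)$ of $C_W$ and a vector $\lambda\neq0$, such that $s'_j(x)=0$ for $j\in J$ and $\sum_{j\in J}\lambda_jds'_j(x)=\xi$. These are $|J|+\dim W$ independent conditions on the pencil. Up to scaling, $(x,\xi,\lambda)$ depends on fewer parameters, so a general pencil has no such point.

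A characteristic point of $\theta+\eta'$ on $W$ is described by a point $(x,\xi)$ of $C_W$, which imposes $\dim W$ independent conditions on the pencil. Next let $\theta$ be non trivial, and consider a characteristic point of $\theta$ on $W\cap H'_J$. Either it is one of the finitely many characteristic points of $\theta$ on $W$, or it is described by a triple $(x,\xi,\lambda)$ with $\lambda\neq0$, subject to the $|J|+\dim W$ independent conditions
$$
s'_j(x)=0\quad(j\in J),\qquad\theta(x)+\sum_{j\in J}\lambda_jds'_j(x)=\xi .
$$
In both descriptions there are at most as many parameters as conditions. Hence the set of pairs $(\theta,\eta')$ equipped with three distinct such points has dimension at most that of the set of all pairs. The pairs with infinitely many characteristic points thus form a set of codimension at least $3$. A general $\eta'$ belongs to no such pair, which proves (2).

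If $x$ is required to lie in a smaller old stratum, the number of parameters drops, by (1) for that stratum. So for a given $\theta$, over any extension of $k$, a general pencil has no such point. Finally, for $j\notin J$, a general $s'_j$ does not vanish at the finitely many characteristic points of a given non trivial $\theta$ on $W\cap H'_J$. This proves (3).

\section{Proof of Theorem \ref{main}}\label{proof}

Let $(X,Z,\F,\omega)$ be a datum, with $X$ of pure dimension, and let $U=X\setminus Z$. We construct a class $e_Z(X,\F,\omega)$ in $R(k)$. The character $\varepsilon_Z(\F,\omega)$ will be the inverse of its determinant.

\subsection{}\label{notation} For a stratum $W$, a subset $T$ of $X$ and a form $\alpha$, let $\Sigma_T(W,\alpha)$ be the sum of the classes $e_x(\F_{|W},\alpha_{|W})$ over the characteristic points $x$ of $\alpha$ on $W$ which lie in $T$.

Let $K=k(c)$, and let $P$ be a finite set of isolated characteristic points of a form $\alpha+c\alpha'$ on $X_K$. For a place $v$ of $K$, let $e_{v,T}\in R(K_v)$ be the sum of the classes of those points of $P\otimes_KK_v$ which have a centre in $T$. It is unramified for almost all $v$. We set
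$$
\partial_TP=\sum_v\partial_v(e_{v,T})\in R(k).
$$
Suppose that $T$ is closed and proper over $k$. A point of $P$ lying in $T_K$ then has a centre in $T$ at every place. By \eqref{reciprocity}, \emph{removing the points of $T_K$ from $P$ does not change $\partial_TP$}.

When $P$ is the set of all characteristic points of $\alpha+c\alpha'$ in $U_K$, we write $\langle\alpha,\alpha'\rangle_{Z}^X$ for $\partial_ZP$. We define $\langle\alpha,\alpha'\rangle^W_Z$ in the same way on a stratum $W$.

\begin{lem}\label{line} Let $\eta$ be admissible, let $P$ be the set of characteristic points of $\omega+c\eta$, and let $T$ be a subset of $U$. Then
\begin{equation}\label{line1}
\partial_TP=\sum_I\beta_I\,\Sigma_T(H_I,\omega)-\Sigma_T(X,\eta).
\end{equation}
If $(\eta,\eta')$ is admissible, then
\begin{equation}\label{line2}
\langle\eta,\eta'\rangle^X_Z=\sum_J\beta_J\,\Sigma_Z(H'_J,\eta)-\sum_I\beta_I\,\Sigma_Z(H_I,\eta').
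\end{equation}
\end{lem}

For $v\neq0$, the centres in $U$ lie outside $H$ by Lemma \ref{limit}. By Proposition \ref{continuity}, the places $v\neq0,\infty$ contribute nothing to $\partial_TP$. Writing $\omega+c\eta=c(\eta+c^{-1}\omega)$, we see in the same way that $v=\infty$ contributes $-\Sigma_T(X,\eta)$. The contribution of $v=0$ is given by Lemma \ref{limit} and Proposition \ref{restriction}, whose hypotheses hold by \ref{admissible}. This proves \eqref{line1}.

For \eqref{line2}, we may include the characteristic points of $\eta+c\eta'$ which lie in $Z_K$, by \ref{notation}. The same computation then applies, with Proposition \ref{restriction} used both at $0$ and at $\infty$.

\begin{prop}\label{plane} If $(\eta,\eta')$ is admissible, then
$$
\sum_J\beta_J\,\langle\omega,\eta\rangle_Z^{H'_J}+\langle\eta,\eta'\rangle^X_Z=\sum_I\beta_I\,\langle\omega,\eta'\rangle_Z^{H_I}.
$$
\end{prop}

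Let $K=k(c,c')$ be the function field of $\Pb^2$, and let $P$ be the finite set of characteristic points of $\omega+c\eta+c'\eta'$ over $K$. Choose a projective closure $\overline{X}$ of $X$. By flattening, there is a normal projective surface $Y$, birational over $\Pb^2$, such that the closure of $P$ in $\overline{X}\times Y$ is finite over $Y$.

A \emph{flag} is a pair $(E,v)$, where $E$ is an integral curve on $Y$ and $v$ is a place of $k(E)$. Let $K_E$ be the henselization of $K$ along $E$. Let $K_{E,v}$ be its unramified extension with residue field $k(E)_v$. A point of $P\otimes K_{E,v}$ has a first centre in $\overline{X}$, for the valuation of $E$. That centre has in turn a centre for $v$, which we call the second centre. For $e\in R(K_{E,v})$, take the iterated residue of $e\cup\{-c,-c'\}$ and corestrict it to $k$, separately for the rank and the determinant. We denote the result by $\partial_{E,v}(e)$.

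Let $q$ be a closed point of $Y$. Above the henselization $Y_{(q)}$, the closure of $P$ is a disjoint union of local schemes. Add the classes of the generic points of those whose closed point lies above $Z$. This gives a class over the function field of $Y_{(q)}$. At any flag through $q$, it restricts to the sum $e_{E,v}$ of the classes of the points whose second centre is in $Z$. By \ref{kato}, the sum of the $\partial_{E,v}(e_{E,v})$ over the flags through $q$ is zero.

Write $e_{E,v}=e'_E+e''_{E,v}$. Here $e'_E$ collects the points whose first centre is in $Z$, and $e''_{E,v}$ collects those whose first centre is in $U$ and whose second centre is in $Z$. The class $e'_E$ is defined over $K_E$, and it vanishes for all but finitely many $E$. By reciprocity on the complete curve $E$, we have $\sum_v\partial_{E,v}(e'_E)=0$. Summing over $q$ therefore gives
\begin{equation}\label{flags}
\sum_{(E,v)}\partial_{E,v}(e''_{E,v})=0,
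\end{equation}
provided that this sum is finite. We now compute its terms, which will show that it is.

Suppose that $E$ is contracted to a point of $\Pb^2$. By Lemma \ref{limit}, a first centre in $U$ is a characteristic point, on some stratum, of the form attached to that point of $\Pb^2$. By \ref{admissible}(2), it lies above a closed point of $U$. The second centre is then in $U$ as well, so $e''_{E,v}=0$.

Suppose that $E$ maps onto a curve other than the three coordinate lines. A first centre in $U$ lies outside $H\cup H'$ by Lemma \ref{limit}, and $e''_{E,v}$ is unramified along $E$ by \ref{continuity}(2). Since $c$ and $c'$ are units along $E$, the residue vanishes.

On the line $c=0$, Lemma \ref{residue} shows that the first residue is $\ct_c(e''_{E,v})\cup(-c')$. We compute this constant term by Proposition \ref{restriction}, applied over the perfect closure of $k(c')_v$ to $\theta=\omega+c'\eta'$. The sum over $v$ is then $\sum_I\beta_I\langle\omega,\eta'\rangle_Z^{H_I}$. By antisymmetry of the symbol, the line $c'=0$ contributes $-\sum_J\beta_J\langle\omega,\eta\rangle_Z^{H'_J}$.

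On the line at infinity, put $t=1/c$ and $c''=c'/c$. Since $\{-c,c\}=0$, we have $\{-c,-c'\}=-\{-t,-c''\}$. The form is $t^{-1}(t\omega+\eta+c''\eta')$, and the first centres in $U$ lie outside $H\cup H'$. By Lemma \ref{residue} and Proposition \ref{continuity}, this line contributes $-\langle\eta,\eta'\rangle^X_Z$. Thus \eqref{flags} is the required identity.

\subsection{}\label{definition} We now define $e_Z(X)=e_Z(X,\F,\omega)$ by induction on $\dim X$. For a stratum $W$, we write $e_Z(W)$ for the class of the datum $(W,Z\cap W,\F_{|W},\omega_{|W})$. Choose an admissible pencil $\eta$, and define $e_Z(X)$ by
\begin{equation}\label{def}
\sum_I\beta_I\,e_Z(H_I)=\Sigma_Z(X,\eta)+\langle\omega,\eta\rangle^X_Z .
\end{equation}
The term with $I=\emptyset$ is $e_Z(X)$, and the other terms are known by induction.

We show that the result does not depend on $\eta$. By Lemma \ref{bertini}, it is enough to compare the two members of an admissible pair $(\eta,\eta')$. Consider
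$$
S=\sum_{I,J}\beta_I\beta_J\,e_Z(H_I\cap H'_J).
$$
Only the term $I=J=\emptyset$ is in question. Let $S$ and $S'$ be the values obtained when it is defined by $\eta$ and by $\eta'$ respectively. By induction, \eqref{def} holds for every admissible pencil on the strata of smaller dimension. Hence
\begin{align*}
S&=\sum_J\beta_J\bigl(\Sigma_Z(H'_J,\eta)+\langle\omega,\eta\rangle_Z^{H'_J}\bigr),\\
S'&=\sum_I\beta_I\bigl(\Sigma_Z(H_I,\eta')+\langle\omega,\eta'\rangle_Z^{H_I}\bigr).
\end{align*}
These are equal by \eqref{line2} and Proposition \ref{plane}. The result does not depend on $C$ either, since a pencil which is admissible for the union of two choices is admissible for each of them.

If $k$ is finite, the general pencils used here may exist only over the extensions $k_n$ of large degree $n$. This does no harm. All terms of \eqref{def} commute with extension of scalars. An identity in $R(k)$ can be checked over two extensions of coprime degrees. Finally, by B\'ezout's identity, a family of classes in the $R(k_n)$, for $n$ large, which is compatible with restriction comes from a unique class in $R(k)$.

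\subsection{} We set $\varepsilon_Z(\F,\omega)=\det(e_Z(X,\F,\omega))^{-1}$, and we check the assertions of Theorem \ref{main} by induction on $\dim X$.

Assertion (1) follows from \eqref{def}, whose right side has the same properties. For (2), the pullback of an admissible pencil by $h$ is admissible. A point over a henselian valued field with centre in $Z$ lifts uniquely to a point with centre in $Z'$. The right side of \eqref{def} is therefore the same for $X$ and for $X'$.

For (3), let $\eta$ be admissible for $Z$. It is then admissible for $Z'$. Let $T=Z'\setminus Z$, and let $P$ be the set of characteristic points of $\omega+c\eta$ in $U_K$. By \ref{notation},
$$
\langle\omega,\eta\rangle^X_{Z'}=\partial_{Z'}P=\langle\omega,\eta\rangle^X_Z+\partial_TP .
$$
We subtract the formulas \eqref{def} for $Z'$ and for $Z$, and we use \eqref{line1}. This gives
$$
\sum_I\beta_I\bigl(e_{Z'}(H_I)-e_Z(H_I)-\Sigma_T(H_I,\omega)\bigr)=0,
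$$
whence $e_{Z'}(X)=e_Z(X)+\Sigma_T(X,\omega)$ by induction. Clearly $e_\emptyset(X)=0$. Taking $Z=\emptyset$ and $Z'=\{x\}$ shows that $e_{\{x\}}(X)$ is the class $e_x(\F,\omega)$ of Definition \ref{local} when $\omega$ is regular at $x$. This proves (3), and (6) follows from Definition \ref{local}.

If $Z=X$, then $U$ is empty and the last term of \eqref{def} vanishes. By Proposition \ref{pencilformula} and induction, $e_X(X)=[R\Gamma(X_{\bk},\F)]$. This proves (4).

By \ref{rules}(3), assertion (5) reduces to the equality of $\det(e_0(\Phi_!,dt))^{-1}$ with $\varepsilon(\A^1_{(0)},\Phi_!,dt)$. This is Laumon's formula (\cite{La87}, 3.5.1.1), and the argument over a perfect field is as follows. Let $\G$ be the Gabber-Katz extension of $\Phi_!$ to $\A^1$. The complex $\lambda\mapsto R\Gamma_c(\A^1_{\bk},\G\otimes\Lc(\lambda t))$ is lisse on $\Gm$ and tame at $0$. At $\infty$ it is the complex $\Vc_0((t)_0,1/\lambda)$, whose slopes are less than $1$ (\cite{La87}, 2.3 and 2.4). By the Hasse-Arf theorem, its determinant is tame on $\Gm$. The constant term of this determinant at $\infty$ is therefore its fiber at $\lambda=1$. The inverse of that fiber is the local $\varepsilon$-factor, by (\cite{G1}, 9.2). This completes the proof of Theorem \ref{main}.

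\section{Curves, and proof of Theorem \ref{nogo}}\label{last}

\begin{prop}\label{curves} Let $x$ be a rational point of a smooth connected curve $X$, let $\omega$ be a nonzero meromorphic $1$-form, and let $r$ be the generic rank of $\F$. Then
$$
\frac{\varepsilon_{\{x\}}(\F,\omega)}{\varepsilon_{\{x\}}(\Lambda,\omega)^r}=\frac{\varepsilon(X_{(x)},\F,\omega)}{\varepsilon(X_{(x)},\Lambda,\omega)^r}.
$$
\end{prop}

If $\omega$ is the differential of a uniformizer, this follows from \ref{main}(5). Let $\chi$ be the generic determinant of $\F$, and let $\chi(u)$ be the residue of $\chi\cup u$ at $x$. This is the symbol of local class field theory. The right side is multiplied by $\chi(u)$ when $\omega$ is multiplied by $u$, cf. (\cite{De73}, \S5) and (\cite{G1}, \S9). We prove the same for the left side.

Given two forms, we shrink $X$ and choose $\eta=d\log f$ without zero or pole, such that neither form is a constant multiple of $\eta$. Write one of them as $\omega=u\eta$. We may assume that $\F$ is lisse and $u$ is invertible outside $x$. The pencil $\eta$ is then admissible. Outside $x$, the form $\omega+c\eta$ has a single characteristic point, given by $u=-c$, with residue field $k(X)$.

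This point is a zero of order $p^n$, the inseparable degree of $k(X)$ over $k(c)$. Deform it into simple zeros. By \ref{continuity}(2) and \ref{gauss}, the class of the constant sheaf there has rank $-p^n$ before induction. The class of the virtual sheaf $\F-r\Lambda$ is therefore induced from $(0,\chi^{-p^n})$. By the projection formula for residues, $\langle\omega,\eta\rangle^X_{\{x\}}=(0,\chi(u)^{-1})$ for this virtual sheaf. By \eqref{def}, the left side of the proposition at $u\eta$ is thus $\chi(u)$ times its value at $\eta$, as required.

\subsection{} We now prove Theorem \ref{nogo}. Let $(s,y_1,y_2)$ be the coordinates of $\A^3$, and put $t=s+y_1y_2$. Let $\F$ be the extension by zero of $\Lc(t/s^p)$. On the $(t,s)$-plane, the singular support of this sheaf is the union of the zero section and of the line spanned by $dt$ along $s=0$ (\cite{Be16}, 1.6). Since $dt$ vanishes nowhere on $\A^3$, the same description bounds $SS(\F)$. Along $s=0$, the forms $ds$ and $dt$ are proportional only at the origin. So the origin is isolated for $ds$.

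We have $\F\simeq\Lc(s^{1-p})\otimes\Lc(y_1y_2/s^p)$ outside $s=0$. By the proof of \ref{rules}(4), the nearby cycles of the second factor at the origin are $\Lambda(-1)[-2]$. Hence $R\Phi_s(\F)_0\simeq\Lc(s^{1-p})(-1)[-2]$.

Assume that $\delta$ satisfies (1) and (2). The residue of $s^{1-p}d\log(1-s^{p-1})$ is $1$. By \ref{rules}(3) and Proposition \ref{curves}, it follows that
\begin{equation}\label{nontrivial}
\delta(1-s^{p-1})\neq1.
\end{equation}

For every unit $\tau$ of $\Ow$, the substitution $(y_1,y_2)\mapsto(\tau y_1,\tau^{-1}y_2)$ is an automorphism of $\Ow$ which preserves $s$ and $\F$. Thus $\delta(1+\tau y_1)$ does not depend on $\tau$. Given $w\in\Ow$, choose $\tau\in\mathbb{F}_p^\times$ such that $\tau+w$ is a unit. Then
$$
(1+wy_1)(1+\tau y_1)=1+(\tau+w+\tau wy_1)y_1 ,
$$
so that $\delta(1+wy_1)=1$. The same holds for $y_2$. Hence $\delta$ is trivial on $1+(y_1,y_2)$.

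On the other hand, the substitution $y_2\mapsto y_2+y_1^{p-1}-s^{p-1}$ adds $(y_1/s)^p-y_1/s$ to $t/s^p$. It therefore preserves $s$ and the isomorphism class of $\F$. We get
$$
1=\delta(1+y_2)=\delta(1+y_2+y_1^{p-1}-s^{p-1})=\delta(1-s^{p-1}),
$$
which contradicts \eqref{nontrivial}.

\begin{rema}\label{two} Theorem \ref{main} is false for $p=2$. Over $\mathbb{F}_2$, the quadratic forms $y_1y_2$ and $y_1^2+y_1y_2+y_2^2$ have the same differential. Their vanishing cycles at the origin are unramified of rank $1$, and they differ by the unramified quadratic character. Their local $\varepsilon$-factors therefore differ by a sign, so no invariant of $(\F,df)$ can satisfy \ref{main}(5).
\end{rema}

\begin{thebibliography}{SGA$4\frac12$}

\bibitem[Ab22]{Abe} T. Abe, ``Ramification theory from homotopical point of view, I'', arXiv:2206.02401.

\bibitem[Be07]{Be07} A. Beilinson, ``Topological $\mathcal{E}$-factors'', Pure Appl. Math. Q. 3 (2007), pp. 357-391.

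\bibitem[Be16]{Be16} A. Beilinson, ``Constructible sheaves are holonomic'', Selecta Math. 22 (2016), pp. 1797-1819.

\bibitem[De73]{De73} P. Deligne, ``Les constantes des \'equations fonctionnelles des fonctions $L$'', Lecture Notes in Mathematics 349, Springer, 1973, pp. 501-597.

\bibitem[DH81]{DH} P. Deligne and G. Henniart, ``Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$'', Invent. Math. 64 (1981), pp. 89-118.

\bibitem[DI87]{DI} P. Deligne and L. Illusie, ``Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham'', Invent. Math. 89 (1987), pp. 247-270.

\bibitem[Gu19a]{G1} Q. Guignard, ``Geometric local epsilon factors'', arXiv:1902.06523 (v3).

\bibitem[Gu19b]{G2} Q. Guignard, ``Geometric local $\varepsilon$-factors in higher dimensions'', arXiv:1908.05888.

\bibitem[HS21]{HS} D. Hansen and P. Scholze, ``Relative perversity'', arXiv:2109.06766.

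\bibitem[Il79]{Il79} L. Illusie, ``Complexe de de Rham-Witt et cohomologie cristalline'', Ann. Sci. \'Ec. Norm. Sup. 12 (1979), pp. 501-661.

\bibitem[Il94]{Il94} L. Illusie, ``Autour du th\'eor\`eme de monodromie locale'', Ast\'erisque 223 (1994), pp. 9-57.

\bibitem[JSS14]{JSS} U. Jannsen, S. Saito and K. Sato, ``\'Etale duality for constructible sheaves on arithmetic schemes'', J. reine angew. Math. 688 (2014), pp. 1-65.

\bibitem[Ka86]{Ka} K. Kato, ``A Hasse principle for two dimensional global fields'', J. reine angew. Math. 366 (1986), pp. 142-183.

\bibitem[La87]{La87} G. Laumon, ``Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil'', Publ. Math. IH\'ES 65 (1987), pp. 131-210.

\bibitem[Or06]{Or} F. Orgogozo, ``Modifications et cycles proches sur une base g\'en\'erale'', Int. Math. Res. Not. (2006), Art. ID 25315.

\bibitem[Pa12]{Pa} D. Patel, ``De Rham $\mathcal{E}$-factors'', Invent. Math. 190 (2012), pp. 299-355.

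\bibitem[Sa93]{Sa93} T. Saito, ``$\varepsilon$-factor of a tamely ramified sheaf on a variety'', Invent. Math. 113 (1993), pp. 389-417.

\bibitem[Sa17]{Sa17} T. Saito, ``The characteristic cycle and the singular support of a constructible sheaf'', Invent. Math. 207 (2017), pp. 597-695.

\bibitem[Se58]{Se} J.-P. Serre, ``Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$'', Symposium internacional de topolog\'ia algebraica, Mexico, 1958, pp. 24-53.

\bibitem[SGA$4\frac12$]{SGA} P. Deligne, \emph{Cohomologie \'etale}, Lecture Notes in Mathematics 569, Springer, 1977.

\bibitem[Ta19]{Ta1} D. Takeuchi, ``Characteristic epsilon cycles of $\ell$-adic sheaves on varieties'', arXiv:1911.02269.

\bibitem[Ta20]{Ta2} D. Takeuchi, ``On continuity of local epsilon factors of $\ell$-adic sheaves'', arXiv:2003.06931.

\bibitem[UYZ]{UYZ} N. Umezaki, E. Yang and Y. Zhao, ``Characteristic class and the $\varepsilon$-factor of an \'etale sheaf'', arXiv:1701.02841.

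\bibitem[Ya09]{Ya} S. Yasuda, ``The product formula for local constants in torsion rings'', J. Math. Sci. Univ. Tokyo 16 (2009), pp. 199-230.

\bibitem[Zh23]{Zh} T. Zhou, ``On the stability of vanishing cycles of \'etale sheaves in positive characteristic'', arXiv:2307.00416.

\end{thebibliography}

\end{document}
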